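\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathcal H^{N-1}}
\newcommand{\Rot}{\mathcal R}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Global Mumford-Shah minimizers need not be cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension we construct a global Mumford-Shah minimizer whose singular set is a logarithmic spiral: it is smooth away from the origin, and dilating it amounts to rotating it. We obtain minimizers of the Mumford-Shah energy with an isolated singularity at which there is a continuum of blow-up limits, none of them conical. In particular, in these dimensions there is no monotonicity formula whose equality case characterizes cones. This answers questions of David and Lemenant in the negative.
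\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The singularities of Mumford-Shah minimizers are studied through their blow-up limits, which are the global minimizers of Bonnet \cite{b}. A global minimizer consists of a closed set $K\subset\R^N$ and a function $u$ on $\R^N\setminus K$ which minimize
$$\int_{B\setminus K}|\nabla u|^2\,dX+\Hh(K\cap B)$$
in every ball $B$, under a separation constraint recalled in Definition \ref{defms}. This class is invariant under the rescalings
$$u_r(X)=r^{-1/2}u(rX),\qquad K_r=r^{-1}K .$$

In the plane the classification is now complete. After the work of Bonnet \cite{b}, Bonnet and David \cite{bd}, and David and L\'eger \cite{dl}, Deangelis \cite{dea} has proved that a nonempty $K$ is a line, a half-line or a propeller, which settles the Mumford-Shah conjecture (see also \cite{oai}, and \cite{dlf} for the underlying theory). In particular $K$ is always a cone. One of the tools behind this result is Bonnet's monotonicity formula.

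Much less is known for $N\ge3$. The classical examples, listed in \cite[Section 76]{d}, are all cones. Lemenant proved in \cite{lmg} that if $K$ is a sufficiently smooth cone, then $u$ is homogeneous of degree $1/2$ up to locally constant functions. He observed there that it is natural to expect $K$ to be a cone in all cases, but that no proof is available. In \cite{lrig} he showed that
\begin{equation}\label{phi}
\varphi_{X_0}(r)=\frac1r\int_{B(X_0,r)\setminus K}\frac{|\nabla u|^2}{|X-X_0|^{N-2}}\,dX
\end{equation}
is nondecreasing when $K$ lies in a cone with vertex $X_0$ and satisfies certain spectral and topological conditions. He deduced a rigidity theorem for the half-plane in $\R^3$. A formula without a priori assumptions on $K$ would open the way to tangent cones and dimension reduction, as for minimal surfaces. The basic problem is thus the following; see \cite[page 572]{d} and the introductions of \cite{lmg,lrig}.

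\begin{question}\label{quest}
Is there a substitute for Bonnet's monotonicity formula in higher dimensions? Is the singular set of a global minimizer, or at least of a blow-up limit, always a cone?
\end{question}

We show that in high dimensions the answer is no. We write $\R^N=\C\times\R^{N-2}$ and $\Rot_\theta(x,z)=(e^{i\theta}x,z)$.

\begin{thm}\label{mainth}
There is $N_0$ such that for every $N\ge N_0$ there exist $a\neq0$ and a reduced global minimizer $(u,K)$ in $\R^N$ with the following properties.
\begin{enumerate}
\item For every $r>0$ we have $K_r=\Rot_{a\log r}K$ and $u_r=u\circ\Rot_{-a\log r}$.
\item $K\setminus\{0\}$ is a smooth hypersurface, and $K$ is not a cone.
\item $K$ is the boundary of an open set $\Omega$, and $u+\one_\Omega$ minimizes
$$\int_{B_1}|\nabla v|^2\,dX+\Hh(J_v)$$
among all $v\in SBV(B_1)$ that coincide with it near $\partial B_1$. Its blow-up limits at the origin are exactly the pairs $(u\circ\Rot_{-\theta},\Rot_\theta K)$, $\theta\in\R$.
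\end{enumerate}
\end{thm}

No topological constraint is imposed in (3). Thus blow-up limits at an isolated singularity need not be unique, and it may happen that none of them is a cone.

\begin{cor}\label{maincor}
Let $N\ge N_0$.
\begin{enumerate}
\item Let $\Phi$ be any real-valued function on the reduced global minimizers of $\R^N$ such that $r\mapsto\Phi(u_r,K_r)$ is always monotone. Then this map is constant for some minimizer whose singular set is not a cone.
\item There are a reduced global minimizer $(u,K)$ and a point $X_0\in K$ for which the function \eqref{phi} is not monotone.
\end{enumerate}
\end{cor}

Formulas that carry no such rigidity, like the truncated one of Bucur and Luckhaus \cite{bl}, are not affected. Non-unique blow-ups are known in other problems, for instance for harmonic and $p$-harmonic maps into specially designed targets \cite{white,hirsch} and for the interface of Allen and Kriventsov \cite{ak}. In those examples a monotonicity formula holds and every blow-up is homogeneous. Here homogeneity itself fails, for the standard isotropic functional.

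Let us explain why $K$ rotates. If one tries to derive a formula of Weiss type \cite{weiss}, the derivative of $\int_{\partial B_r}u^2$ contains the jump of $u^2$ across $K$ multiplied by $X\cdot\nu$. This is the term without a sign that is removed in \cite{lrig} by the conical assumption. We look instead at the conservation law associated with rotations. For a cone it reads
\begin{equation}\label{torque0}
\int_{\mathbb S^{N-1}}u\,\partial_\theta u=0 .
\end{equation}
Since $u$ jumps, this is a nontrivial condition. It holds for configurations with a suitable mirror symmetry, but a chiral configuration may violate it, and then has to turn.

The proof has three steps. First, we reduce the Euler--Lagrange equations for a spiral to a free boundary problem in the plane. As $N\to\infty$, this problem becomes the self-similar equation for a curve shortening flow coupled with the heat equation. That parabolic equations appear as high-dimensional limits of elliptic ones is an idea found in Perelman \cite{per} and Davey \cite{davey}, and it is close to Ilmanen's elliptic regularization \cite{ilm}.

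Second, we prove that solutions of the planar problem that are smooth uniformly in $N$ give minimizers when $N$ is large. This is in the spirit of Lawlor's criterion for cones \cite{lawlor} and of Morini's calibrations for a large fidelity parameter \cite{morini}. Our argument combines a tilt excess, of the kind used in \cite{fhls}, with a Hardy inequality whose constant improves with $N$.

Third, we build a chiral solution of the planar problem. The main difficulty is that $1/4$ has to be a Neumann eigenvalue of every region where the function does not vanish, while the problem has no free parameter. We start from an Abresch--Langer curve \cite{al} with many self-intersections and open each crossing into a small neck. The necks are explicit capillary flows, of the same kind as those of Crapper \cite{crapper} and Kinnersley \cite{kin}. As in \cite{cdv}, the low spectrum is then that of a finite graph. Its conductances depend on the size of the necks, which is in turn fixed by the amplitude of the eigenfunction, and this allows us to adjust the eigenvalue. Each crossing can be opened in two ways, and we make a choice that violates \eqref{torque0}.

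The dimension $N_0$ given by the proof is very large and we do not estimate it. The law \eqref{torque0} holds in every dimension, but Question \ref{quest} remains open for $N=3$.

\section{Preliminaries}

We identify $\R^2$ with $\C$, and a dot always denotes the real scalar product. We write $B_r=B(0,r)$, and $A\asymp B$ when $A/B$ lies between two positive constants. A pair $(u,K)$ is admissible if $K\subset\R^N$ is closed and $u\in W^{1,2}(B_r\setminus K)$ for all $r$.

\begin{defin}[\cite{b,d}]\label{defms}
An admissible pair $(v,L)$ is a competitor for $(u,K)$ in a ball $B$ if the two pairs agree outside $B$, and any two points outside $B\cup K$ that are separated by $K$ are also separated by $L$. We call $(u,K)$ a global minimizer if
$$\int_{B\setminus K}|\nabla u|^2+\Hh(K\cap B)\le\int_{B\setminus L}|\nabla v|^2+\Hh(L\cap B)$$
for all such $B$ and $(v,L)$. It is reduced if there is no competitor in which $L$ is a proper subset of $K$ and $v$ extends $u$.
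\end{defin}

We refer to \cite{afp} for $SBV$ functions and sets of finite perimeter. We denote by $J_g$ the jump set of $g$, by $[g]$ its jump, by $\partial^*F$ the reduced boundary of $F$, and by $\nu_F$ the outer normal. If $L$ is closed with finite $\Hh$-measure, a bounded function of class $W^{1,2}$ outside $L$ is in $SBV$ and jumps only on $L$ \cite[Proposition 4.4]{afp}. If $g\in SBV\cap L^\infty$ has compact support, $g^+$ is its trace on $\partial^*F$ from inside $F$, and $\mathbf A$ is a Lipschitz vector field, the product rule for $g\one_F$ gives
\begin{equation}\label{GG}
\Big|\int_F(g\div\mathbf A+\nabla g\cdot\mathbf A)-\int_{\partial^*F}g^+\mathbf A\cdot\nu_F\Big|\le\int_{J_g\setminus\partial^*F}|[g]|\,|\mathbf A| .
\end{equation}
We use freely the local $C^{1,\alpha}$ and Schauder estimates, up to the boundary, for elliptic equations with a conormal boundary condition.

\section{Spiral pairs and a balancing law for cones}

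Let $N=n+2$. For $X=(x,z)\in\C\times\R^n$ and $a\in\R$ we set
$$t=|z|,\quad R=|X|,\quad \Lambda=\sqrt{2n+1},\quad h=\Lambda^{-2},\quad y=\Lambda e^{-ia\log t}\,\frac xt\in\C .$$
For a function $w(y)$ we write
$$Z=(1+ia)y,\qquad Dw=Z\cdot\nabla w-\tfrac12w,\qquad P(w)=|\nabla w|^2+h(Dw)^2 .$$
Let $\Gamma\subset\C$ be a finite disjoint union of smooth Jordan curves. Let $w$ be smooth up to the boundary in each component of $\C\setminus\Gamma$, and zero in the unbounded one. The \emph{spiral pair} associated with $(\Gamma,w,a)$ is
\begin{equation}\label{lift}
K=\{X: z\ne0,\ y\in\Gamma\}\cup\{0\},\qquad u(X)=(t/\Lambda)^{1/2}w(y),
\end{equation}
with $u=0$ for $z=0$. It is admissible and satisfies (1) of Theorem \ref{mainth}.

Since $\partial_ty=-Z/t$, we have $\partial_tu=-(\Lambda t)^{-1/2}Dw$. Using $\div Z=2$ and $\Delta=\Delta_x+\partial_t^2+\frac{n-1}t\partial_t$, we find
\begin{equation}\label{form1}
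|\nabla u|^2=\frac\Lambda tP(w),\qquad
\Delta u=\Big(\frac\Lambda t\Big)^{3/2}\Big(\div(\nabla w+hZ\,Dw)-\tfrac12Dw\Big).
\end{equation}
Let $\nu$ be the gradient of a signed distance to $\Gamma$, let $k=\div\nu$, and let $m=(1+h(Z\cdot\nu)^2)^{1/2}$. The unit vector field
$$\mathbf n=m^{-1}\big(e^{ia\log t}\nu,\ -\sqrt h\,(Z\cdot\nu)\,z/t\big)$$
is normal to $K$. Since $\nabla\nu=k\,(i\nu)\otimes(i\nu)$ and $2h(n-1)=1-3h$, we obtain
\begin{equation}\label{form2}
\nabla u\cdot\mathbf n=\Big(\frac\Lambda t\Big)^{1/2}\frac{(\nabla w+hZ\,Dw)\cdot\nu}{m},\qquad \div\mathbf n=\frac\Lambda tH,
\end{equation}
where
$$H=\frac{1+h|Z|^2}{m^3}\,k-\frac{1-3h}{2m}\,Z\cdot\nu+\frac{ha}{m^3}\,(iZ)\cdot\nu .$$

\begin{defin}
We call $(\Gamma,w,a)$ a profile in dimension $N$ if
\begin{gather}
\div(\nabla w+hZ\,Dw)=\tfrac12Dw\ \text{ in }\C\setminus\Gamma,\qquad(\nabla w+hZ\,Dw)\cdot\nu=0\ \text{ on }\Gamma,\label{eqw}\\
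H+P(w^{\rm in})-P(w^{\rm out})=0\ \text{ on }\Gamma.\label{eqk}
\end{gather}
The boundary condition in \eqref{eqw} holds on both sides, and ``out'' is the side to which $\nu$ points.
\end{defin}

Equation \eqref{eqk} does not depend on the orientation. Solving it for the curvature, we write it as $k=k^*$. The quantity $k^*$ is a smooth function of $h$, $a$, $y$, $\nu$ and of the traces of $w$ and $\nabla w$, and
\begin{equation}\label{kstar}
k^*=\tfrac12Z\cdot\nu+|\nabla w^{\rm out}|^2-|\nabla w^{\rm in}|^2\qquad\text{when }h=0 .
\end{equation}

The next lemma is the balancing law \eqref{torque0}. We write $\partial_\theta w=iy\cdot\nabla w$.

\begin{lem}\label{balance}
If $a=0$ and the spiral pair is a global minimizer, then
$$\int_{\C\setminus\Gamma}w\,\partial_\theta w\,(1+h|y|^2)^{-(N+1)/2}\,dy=0 .$$
\end{lem}

\begin{proof}
Here $K$ is a cone and $u$ is homogeneous of degree $1/2$. Let $\mathbf A=\chi(R)(ix,0)$, where $\chi\in C_c^\infty(0,\infty)$ is nonnegative and not zero. The first variation of the energy along $\mathbf A$ vanishes:
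$$\int\big(|\nabla u|^2\div\mathbf A-2\nabla u\cdot\nabla\mathbf A\,\nabla u\big)+\int_K\big(\div\mathbf A-\mathbf n\cdot\nabla\mathbf A\,\mathbf n\big)=0 .$$
We have $\div\mathbf A=0$, and $\nabla\mathbf A=\chi'(R)\,(ix,0)\otimes X/R$ up to a skew-symmetric matrix. The integral on $K$ vanishes because $X\cdot\mathbf n=0$. Since $\partial_Ru=u/(2R)$, what remains is $\int\chi'(R)R^{-1}u\,\partial_\theta u=0$, which gives \eqref{torque0}. On the unit sphere we have $t=(1+h|y|^2)^{-1/2}$ and $u\,\partial_\theta u=(t/\Lambda)w\,\partial_\theta w$. The image of the surface measure under $X\mapsto y$ is a multiple of $t^N\,dy$, and the lemma follows.
\end{proof}

\section{Minimality in high dimensions}

A sequence of profiles, one in each large dimension $N$, is called \emph{uniform} if $|a|\le1$, the sets $\Gamma$ lie in a fixed disc and have tubular neighborhoods of a fixed radius $2r_0$, and $\Gamma$ and $w$ are bounded in $C^4$. Let $E$ be the set of points enclosed by an odd number of curves of $\Gamma$, and let $\Omega=\{X:z\neq0,\ y\in E\}$. Then $K=\partial\Omega$.

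\begin{prop}\label{minimal}
For a uniform sequence of profiles and all large $N$, the spiral pair $(u,K)$ is a reduced global minimizer. Moreover $u+\one_\Omega$ has the minimizing property stated in (3) of Theorem \ref{mainth}.
\end{prop}

In this section constants do not depend on $N$. Let $w^+$ and $w^-$ be extensions of $w|_E$ and $w|_{\C\setminus\overline E}$, bounded in $C^3$ and supported in a fixed disc. Define $u^\pm$ from $w^\pm$ as in \eqref{lift}. Let $s(y)$ be the signed distance to $\Gamma$, negative in $E$, divided by $r_0$ and truncated at $\pm1$. We regard $s$ as a function of $X$, and set
$$\Xi=(1-s^2)\,\mathbf n,\qquad Y=((1+ia)x,z).$$
We have $R\le2t$ on the supports of $u^\pm$ and $\Xi$. Hence \eqref{form1} and \eqref{form2} give
\begin{equation}\label{b1}
|u^\pm|\le C(R/\Lambda)^{1/2},\qquad|\nabla u^\pm|^2+|\div\Xi|\le C\Lambda/R .
\end{equation}
The expressions in \eqref{eqw} and \eqref{eqk}, computed with $w^\pm$, are uniformly Lipschitz near $\Gamma$ and vanish on $\Gamma$. Therefore
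\begin{equation}\label{b2}
\begin{gathered}
|\nabla u^\pm\cdot\Xi|\le C(\Lambda/R)^{1/2}|s|,\qquad|\Delta u^\pm|\le C(\Lambda/R)^{3/2}|s|,\\
\big|\div\Xi+|\nabla u^+|^2-|\nabla u^-|^2\big|\le C(\Lambda/R)|s| .
\end{gathered}
\end{equation}
Moreover $u^+$ is harmonic in $\Omega$ and $u^-$ is harmonic outside $\overline\Omega$. Finally, $y$ is constant along the flow of $Y$, and
\begin{equation}\label{b3}
Y\cdot\nabla s=Y\cdot\Xi=0,\qquad|Y|\le2R,\qquad\div(Y/R^j)=(N-j)/R^j .
\end{equation}
The point is that $N$ is much larger than $\Lambda\asymp\sqrt N$.

Let $F$ be a set of locally finite perimeter and let $g\in SBV(\R^N)$. Assume that $F\triangle\Omega$ and the support of $g$ are compactly contained in a ball $B$. Put $\Sigma=\partial^*F$, let $u_F=u^+$ on $F$ and $u_F=u^-$ outside $F$, and define
\begin{gather*}
\En(F,g)=\int_B|\nabla u_F+\nabla g|^2+\Hh\big((\Sigma\cup J_g)\cap B\big),\\
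G=\int|\nabla g|^2,\qquad S=\int_\Sigma(1-\Xi\cdot\nu_F)+\Hh(J_g\setminus\Sigma).
\end{gather*}
Thus $\En(\Omega,0)$ is the energy of $(u,K)$ in $B$.

\begin{lem}\label{coercive}
There is $\tau_0\in(0,1)$ such that the following holds for large $N$. If $\En(F,g)<\infty$ and $|g|\le\tau:=\tau_0(R/\Lambda)^{1/2}$, then
$$\En(F,g)-\En(\Omega,0)\ge\tfrac12(G+S),\qquad\int_{\{|g|=\tau\}}\frac\Lambda R\le \frac{C}{\sqrt N}(G+S).$$
\end{lem}

\begin{proof}
The vector fields below are singular at the origin. This is harmless in the Gauss--Green formula, since they are $O(1/R)$ and all the surface integrands are bounded. Until $\tau_0$ is fixed, constants do not depend on it.

Applying the divergence theorem to $(\one_F-\one_\Omega)\Xi$, we get
\begin{multline}\label{ident}
\En(F,g)-\En(\Omega,0)=G+S+2\int\nabla u_F\cdot\nabla g\\
+\int(\one_F-\one_\Omega)\big(\div\Xi+|\nabla u^+|^2-|\nabla u^-|^2\big).
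\end{multline}
On $\Sigma$ put $\mathbf e=1-\Xi\cdot\nu_F$. Then $s^2\le\mathbf e$ and $|\nu_F-\Xi|^2\le2\mathbf e$. By \eqref{b1}--\eqref{b3},
\begin{equation}\label{tilt}
|Y\cdot\nu_F|\le CR\sqrt{\mathbf e},\qquad|\nabla u^\pm\cdot\nu_F|\le C(\Lambda\mathbf e/R)^{1/2}.
\end{equation}
Since $s(\one_F-\one_\Omega)=|s|\one_{F\triangle\Omega}$ and $s=0$ on $K$, the field $sY/R$ gives
\begin{equation}\label{vol}
\int_{F\triangle\Omega}\frac{|s|}R=\frac1{N-1}\int_\Sigma\frac{s\,Y\cdot\nu_F}R\le\frac CN\,S .
\end{equation}

Let $g^\pm$ be the two traces of $g$ on $\Sigma$, and set
$$I=\int\frac{g^2}{R^2},\qquad I'=\int_\Sigma\frac{(g^+)^2+(g^-)^2}R,\qquad S'=\frac{\tau_0^2}\Lambda S .$$
We apply \eqref{GG} to $g^2$, on $F$ and on its complement, first with $\mathbf A=\Xi/R$ and then with $\mathbf A=Y/R^2$. Using $g^2/R\le\tau_0^2/\Lambda$ and \eqref{tilt}, we obtain respectively
$$I'\le C\big(\sqrt{IG}+\Lambda I+S'\big),\qquad(N-2)I\le C\big(\sqrt{IG}+\sqrt{I'S'}+S'\big).$$
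The second inequality gives $NI\le C(G/N+\sqrt{I'S'}+S')$, and the first one gives $I'\le C(NI+G/N+S')$. Hence
\begin{equation}\label{hardy}
NI+I'\le C\Big(\frac GN+\frac{\tau_0^2}\Lambda S\Big).
\end{equation}

Next we apply \eqref{GG} to $g$, with $\mathbf A=\nabla u^+$ on $F$ and $\mathbf A=\nabla u^-$ on its complement. By \eqref{b1}, \eqref{b2} and \eqref{tilt},
$$\Big|\int\nabla u_F\cdot\nabla g\Big|\le C\Lambda\int_{F\triangle\Omega}\frac{|s|}R+C\sqrt{\Lambda I'S}+C\tau_0S .$$
By \eqref{b2}, \eqref{vol} and \eqref{hardy}, the last two terms of \eqref{ident} are therefore bounded by $C(\tau_0+\sqrt{\Lambda/N})(G+S)$. This proves the first assertion, once $\tau_0$ is fixed small enough. The second follows from \eqref{hardy}, because the integral is at most $\Lambda^2\tau_0^{-2}I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minimal}]
Let $(v,L)$ be a competitor of finite energy in a ball $B'$, and let $B$ be a larger concentric ball. Let $F$ be the union of the components of $\R^N\setminus L$ that meet $\Omega\setminus B'$. Then $\partial F\subset L$, and $F=\Omega$ outside $B'$ by the separation condition. Let $g$ be the truncation of $v-u_F$ at the levels $\pm\tau$, and let $\mathcal Z=\{|g|=\tau\}$. Then $g\in SBV$, and it jumps only on $L$. We have $\nabla u_F+\nabla g=\nabla v$ outside $\mathcal Z$, and $|\nabla u_F+\nabla g|^2\le C\Lambda/R$ on $\mathcal Z$. So
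\begin{equation}\label{trunc}
\En(F,g)\le\int_{B\setminus\mathcal Z}|\nabla v|^2+\Hh(L\cap B)+C\int_{\mathcal Z}\frac\Lambda R .
\end{equation}
Lemma \ref{coercive} now shows that $(u,K)$ is a global minimizer. The components of $\R^N\setminus K$ are unbounded, and every point of $K$ is in the closure of two of them. Removing part of $K$ would thus violate the separation condition, so the minimizer is reduced.

Now let $v\in SBV(B_1)$ have finite energy and coincide with $u+\one_\Omega$ near $\partial B_1$. For large $N$ we have $|u^\pm|+\tau\le1/8$ in $B_1$. By the coarea formula there is $\ell\in(1/4,3/4)$ such that $F=\{v>\ell\}$ has finite perimeter in $B_1$ and
$$\Hh(B_1\cap\Sigma\setminus J_v)\le2\int_{\{1/4<v<3/4\}}|\nabla v| .$$
We extend $F$ by $\Omega$ outside $B_1$, and let $g$ be the truncation of $v-\one_F-u_F$ at $\pm\tau$, extended by zero. Then $\{1/4<v<3/4\}\subset\mathcal Z$, so the right-hand side above is at most $\int_{\mathcal Z}(|\nabla v|^2+\Lambda/R)$. Inequality \eqref{trunc} holds with $B=B_1$ and with $\Sigma\cup J_v$ in place of $L$. We conclude again by Lemma \ref{coercive}.
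\end{proof}

\section{A model neck}

At small scales, and when $w$ is negligible on one side, the equations of a profile say that $w$ is harmonic and $k=|\nabla w|^2$. For $0<\gamma<\pi$ let $S_\gamma=\{\zeta=\xi+i\eta:|\eta|<\gamma/2\}$. The map $\varepsilon(\zeta+\sinh\zeta)$ sends $S_\gamma$ onto a channel which joins two opposite sectors of opening $\gamma$. We have $|1+\cosh\zeta|=\cosh\xi+\cos\eta$ and $|\arg(1+\cosh\zeta)|\le|\eta|$. On the lines $\eta=\pm\gamma/2$,
$$\pm\partial_\xi\arg(1+\cosh\zeta)=V(\xi):=\frac{\sin(\gamma/2)}{\cosh\xi+\cos(\gamma/2)} .$$
It follows that this channel, with $w=(\varepsilon\sin(\gamma/2))^{1/2}\xi$, is an exact solution. We need to perturb it uniformly as $\gamma\to0$.

\begin{lem}\label{neck}
For each $\gamma_1<\pi$ there are $c,C>0$ with the following property. Let $0<\gamma\le\gamma_1$ and $L\ge1$. Let $\phi_\pm$ be bounded functions supported in $[-L,L]$, with $\epsilon_0:=L\|\phi\|_\infty/\gamma\le c$. Then there is a unique holomorphic function $\Psi$ on $S_\gamma$, continuous on $\overline S_\gamma$, such that $\Im\Psi(0)=0$, $|\Psi|\le C\epsilon_0(1+|\xi|)$, and for any $\varepsilon>0$ the function $f'=\varepsilon(1+\cosh\zeta)e^{-\Psi}$ satisfies
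\begin{equation}\label{wall}
\pm\partial_\xi\arg f'=\frac{\varepsilon\sin(\gamma/2)}{|f'|}+\phi_\pm\qquad\text{on }\eta=\pm\gamma/2 .
\end{equation}
Moreover the $L^4$ means of $\Psi'$ on squares of side $\gamma$ are at most $C\epsilon_0$.
\end{lem}

\begin{proof}
Let $\psi=\Re\Psi$, and let $\partial_n$ be the outer normal derivative. By the Cauchy--Riemann equations, \eqref{wall} reads
\begin{equation}\label{liou}
\partial_n\psi=V(e^\psi-1)+\phi .
\end{equation}
For bounded integrable data $g=(g_+,g_-)$, let $\mathcal Ng=\bar\psi+\psi^\perp$ be the harmonic function with normal derivative $g$ defined as follows. Its mean $\bar\psi(\xi)$ on vertical segments solves
$$\bar\psi''=-(g_++g_-)/\gamma,\qquad\bar\psi(0)=\bar\psi'(0)=0,$$
and $\psi^\perp$ is bounded. By scaling, the traces of $\psi^\perp$ are convolutions of $g_\pm$ with kernels $\mathcal G(\xi/\gamma)$, for fixed $\mathcal G\in L^1(\R)$. In particular they are bounded by $C\gamma\|g\|_\infty$.

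We work in the space of pairs of continuous functions with the norm $\sup|\psi_\pm|/(1+|\xi|)$. Since $V\le C\gamma e^{-|\xi|}$, the operator $\mathcal T_\gamma\psi=\mathcal N(V\psi)$ is compact. It extends to a norm-continuous family for $\gamma\in[0,\gamma_1]$, and $\mathcal T_0$ is a Volterra operator. We claim that $1-\mathcal T_\gamma$ is injective also for $\gamma>0$.

Let $\psi$ be in its kernel. Then $\partial_n\psi=V\psi$, and $\psi=\Re\Psi$ with $\Psi'$ and $\Psi''$ bounded. On the boundary, $\tanh(\zeta/2)=-V'/V\pm iV$. It follows that the bounded holomorphic function $\Psi''+\tanh(\zeta/2)\Psi'$ is real on the boundary, so it is a real constant $c_1$. Hence
$$\Psi=c_1\zeta\tanh(\zeta/2)+c_2\tanh(\zeta/2)+c_3,\qquad c_2,c_3\in\C .$$
The part of $\psi$ which is odd in $\eta$ is $-\Im c_2\,\Im\tanh(\zeta/2)$. On the upper boundary, $(\partial_n-V)\Im\tanh(\zeta/2)=\cot(\gamma/2)V\ne0$, so $c_2$ is real. The condition $\bar\psi'(0)=0$ then gives $c_2=0$. Now
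$$\psi_1=1+\tfrac\gamma2\cot\tfrac\gamma2-\Re\big(\zeta\tanh(\zeta/2)\big)$$
satisfies $\partial_n\psi_1=V\psi_1$, while nonzero constants do not. So $\psi$ is a multiple of $\psi_1$. Since $\psi_1>0$ for $\xi=0$ and $\bar\psi(0)=0$, we get $\psi=0$.

Thus $(1-\mathcal T_\gamma)^{-1}$ is bounded uniformly in $\gamma$. We solve \eqref{liou} in the form
$$(1-\mathcal T_\gamma)\psi=\mathcal N\big(V(e^\psi-1-\psi)\big)+\mathcal N\phi .$$
The first term on the right is quadratic near $0$ because $V/\gamma$ decays exponentially, and $\|\mathcal N\phi\|\le C\epsilon_0$. The contraction principle gives a solution with $\|\psi\|\le C\epsilon_0$. It is the only small one with $\bar\psi(0)=\bar\psi'(0)=0$, and uniqueness in the statement is understood under this normalization.

We have $|\bar\psi'|+|\partial_n\psi|\le C\epsilon_0$, so the bound on $\Psi'$ follows from the $W^{1,4}$ estimate for the Neumann problem on squares of side $\gamma$. The oscillation of $\Psi$ on these squares is then at most $C\epsilon_0\gamma$. Finally $\partial_\xi\Im\Psi=\mp\partial_n\psi$ has $L^1$ norm at most $C\epsilon_0$ on the boundary, and therefore $|\Im\Psi|\le C\epsilon_0$.
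\end{proof}

\section{Geometric properties of Abresch--Langer curves}

\subsection{The reference curve}
For a curve $\theta\mapsto e^{\rho(\theta)+i\theta}$, the equation $k=\frac12Z\cdot\nu$ is
\begin{equation}\label{ode}
\rho''=(1+\rho'^2)\big(1-\tfrac12e^{2\rho}(1-a\rho')\big).
\end{equation}
For $a=0$ this is the geodesic equation for the length weighted by
$$\mu(y)=e^{-|y|^2/4}.$$
For $a=0$ and small $\delta>0$, let $\rho_\delta$ be the even solution with $\rho_\delta(0)=\log\sqrt2-\delta$. It is periodic, with half-period $\Theta(\delta)$. We have $\rho_\delta'>0$ on $(0,\Theta)$, and $\rho_\delta''\ne0$ at the endpoints. The function $\Theta$ is analytic. By \cite{al} it is strictly monotone, with values in $(\pi/2,\pi/\sqrt2)$. We fix a small $\delta_0$ with $\Theta'(\delta_0)\neq0$.

Let $q$ be a large power of $2$ and let $\omega=2\pi/q$. We choose an odd integer $p$ and $\delta=\delta_0+O(1/q)$ such that $\Theta(\delta)=p\omega/2$, and we write $\rho=\rho_\delta$. This defines a closed immersed curve $\Gamma_0$. \emph{From now on, the constants $c,C>0$ are independent of $q$, and $o(1)$ refers to $q\to\infty$. All estimates are uniform in the parameters introduced below.}

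We use the conformal coordinates $(\theta,\log|y|)$. If we write $\log|y|=\rho(\sigma)$ with $0\le\sigma\le\Theta$, then $\Gamma_0$ is the union of the lines $\theta\pm\sigma\in\omega\mathbb Z$. Its double points, or \emph{vertices}, are
$$e_{i,j}:\quad(\theta,\sigma)=(i\omega/2,j\omega/2),\qquad i+j\text{ even},\quad1\le j\le p-1 .$$
Apart from an inner and an outer face, its complement consists of the \emph{cells}
$$C_{i,j}:\quad|\theta-i\omega/2|+|\sigma-j\omega/2|<\omega/2,\qquad i+j\text{ odd},\quad1\le j\le p-1 .$$
We call the $\theta$ direction horizontal. The opening of $C_{i,j}$ at its two lateral vertices is $\gamma_j=2\arctan\rho'(j\omega/2)\ge c/q$. At horizontal distance $x\le\omega/2$ from such a vertex, the height of the cell is
\begin{equation}\label{height}
\rho(j\omega/2+x)-\rho(j\omega/2-x)=2x\tan(\gamma_j/2)\,(1+O(1/q)).
\end{equation}
So the cell is uniformly bi-Lipschitz equivalent to a rhombus with diagonals $\omega$ and $\gamma_j\omega$. Its area in conformal coordinates is $\frac12\omega^2\tan(\gamma_j/2)(1+o(1))$.

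All our objects will be invariant under the rotation of angle $4\omega$, and we work in the quotient by this rotation. Thus $i\in\mathbb Z/8\mathbb Z$ and, since $p$ is odd, $\Gamma_0$ is parametrized by $\R/8\Theta\mathbb Z$. It passes twice through each vertex, at the $8(p-1)$ parameters $\theta_l=l\omega/2$ with $l\notin p\mathbb Z$. An \emph{edge} is the interval between two consecutive passages.

Given small vectors $b_l\in\R^2$ and a small $a$, let $\rho_l$ solve \eqref{ode} near $\theta_l$, with Cauchy data $(\rho,\rho')(\theta_l)+b_l$. On each edge we take the difference of the Cauchy data, at its midpoint, of the two solutions attached to its endpoints. Let $M_0(b,a)$ be the list of these differences, together with the first component of $b_{l_0}$, for a fixed $l_0$ with $|\rho'(\theta_{l_0})|\ge c$. The source and the target of $M_0$ have the same dimension, and we use maximum norms on both.

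\begin{lem}\label{nondeg}
We have $M_0(0)=0$, $\|D^2M_0\|\le C$ in a ball of radius $c$, and $\|DM_0(0)^{-1}\|\le Cq$.
\end{lem}

\begin{proof}
Only the last assertion needs an argument. Since \eqref{ode} is variational for $a=0$, its linearization has the form $\mathcal J\dot\rho=\dot a\,W\rho'$, with $\mathcal J$ self-adjoint and $W>0$. The solutions of $\mathcal J\dot\rho=0$ are spanned by $\rho'$ and $\partial_\delta\rho$. The second is not $8\Theta$-periodic, because $\Theta'\neq0$.

A vector $(\dot b,\dot a)$ determines a piecewise solution $\dot\rho$ on $\R/8\Theta\mathbb Z$. Its jumps, those of its derivative, and the value $\dot\rho(\theta_{l_0})$ form the vector $DM_0(0)(\dot b,\dot a)$. Pairing the equation with $\rho'$ bounds $|\dot a|$ by a constant times the sum of the absolute values of the jumps. The Green function of $\mathcal J$ then gives the same bound for $\dot\rho$ and $\dot\rho'$, up to a multiple of $\rho'$, which is controlled by $\dot\rho(\theta_{l_0})$. The constants are uniform because $\delta\to\delta_0$, and there are $O(q)$ jumps.
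\end{proof}

\subsection{A chiral way of opening the crossings}
Fix an odd integer $J=p/2+O(1)$. Then $\gamma_J$ tends to some $\gamma_*\in(0,\pi/2)$. We declare the five vertices
$$e_{0,J+1},\quad e_{1,J},\quad e_{-3,J},\quad e_{1,J+2},\quad e_{-1,J+2}$$
\emph{vertical}, and all the others \emph{horizontal}. A horizontal vertex $e_{i,j}$ links the cells $C_{i\pm1,j}$, with weight $1$. A vertical one links the cells $C_{i,j\pm1}$, with weight $(\pi-\gamma_*)/\gamma_*$.

This defines a weighted graph on the cells. Its connected components, indexed by $U$, belong to a finite list independent of $q$. They are bipartite, as one sees from the parity of $(i+j-1)/2$, and each contains a horizontal link. Most of them are cycles of length four. One of them, denoted by $U_0$, is the bent path
$$C_{-2,J}\ \longleftrightarrow\ C_{0,J}\ \longleftrightarrow\ C_{0,J+2},$$
whose first link is horizontal and whose second link is vertical.

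For each $U$ we select an eigenvalue $\kappa_U$ of the weighted graph Laplacian $\mathcal L_U$, and a unit eigenvector $x^U$.
\begin{itemize}
\item For $U\neq U_0$ we take the largest eigenvalue. Testing with the values $\pm1$ at the ends of a horizontal link gives $\kappa_U\ge2$. By the Perron--Frobenius theorem, $\kappa_U$ is simple and the signs of $x^U$ alternate strictly.
\item For $U_0$ we take the first positive eigenvalue. It is simple, and testing with $(2,-1,-1)$ gives $\kappa_{U_0}\le3/2$. An eigenvector of a path cannot vanish at an endpoint, so $x^{U_0}=(x_1,x_2,x_3)$ satisfies
\begin{equation}\label{path}
x_1+x_2+x_3=0,\qquad x_1-x_2=\kappa_{U_0}x_1,\qquad x_1x_3\ne0 .
\end{equation}
\end{itemize}
In both cases $x^U$ takes different values at the two ends of every link.

Choose a cell $C_{i,j}$ of $U$. Let $\gamma_U=\gamma_j$, let $r_U$ and $\mu_U$ be the values of $|y|$ and $\mu$ at its center, and set
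$$\mathfrak m_U=\tfrac12\mu_Ur_U^2\omega^2\tan\frac{\gamma_U}2,\qquad\beta_U=\frac{\gamma_U}{r_U^2\tan(\gamma_U/2)},\qquad T_U^*=\frac{4\beta_U\kappa_U}{\omega^2} .$$
Every cell of $U$ has $\mu$-measure $(1+o(1))\mathfrak m_U$. We may assume $\delta_0$ so small that $0.9\le\beta_U\le1.1$. Then
\begin{equation}\label{dominant}
T_U^*\asymp q^2,\qquad T_U^*\ge T_{U_0}^*+cq^2\quad\text{for }U\ne U_0 .
\end{equation}

\subsection{Inserting the necks}
Let $d=e^{-q}$. We denote by $\mathcal P$ the closed convex set of the following parameters:
\begin{itemize}
\item $(b,a)$ with $|(b,a)|\le d^{2/3}$;
\item for each $U$, a number $T_U\in[T_U^*/2,2T_U^*]$;
\item for each vertex $e$, a number $\ell_e\in[-q,q]$ and two functions $\phi_{e,\pm}\in C([-1,1])$ bounded by $qd$;
\item for each edge, a function $F\in C([0,1])$ bounded by $d$.
\end{itemize}
If $e$ is a link of $U$, we put
$$A_U=e^{-T_U},\qquad\varepsilon_e=e^{\ell_e}A_U,\qquad L_e=\log(2d/\varepsilon_e)=T_U+O(q).$$
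Note that $A_U\le e^{-cq^2}$ is smaller than any fixed power of $d$.

To each point of $\mathcal P$ we associate a set $\Gamma$. The two curves $\rho_l$ corresponding to a vertex $e$ cross at a point $y_e$, within $Cqd^{2/3}$ of $e$. Let $\gamma_e$ be the opening of the two opposite sectors that are to be linked. Then $c/q\le\gamma_e\le\gamma_1$ for a fixed $\gamma_1<\pi$. We apply Lemma \ref{neck} with $\gamma_e$, $L_e$, $\varepsilon_e$ and the functions $\phi_{e,\pm}(\xi/L_e)$. We take Euclidean coordinates centered at $y_e$, with the real axis along the bisector of the two sectors, and let $f_e$ be the primitive of $f'$ with $f_e(0)=0$.

The \emph{neck} at $e$ is the image under $f_e$ of the rectangle $S_{\gamma_e}\cap\{|\xi|\le L_e\}$. Its \emph{walls} are the images of the two long sides. On this rectangle $|\Psi|\le q^Cd$. Hence $\Re f_e'>0$, the map $f_e$ is injective, and $|f_e'|\asymp\varepsilon_ee^{|\xi|}\asymp\varepsilon_e+|f_e|$. The walls are graphs over the axis, on opposite sides of it, at a distance $\asymp\gamma_e|f_e'|$. Their endpoints are $\pm de^{\pm i\gamma_e/2}+O(q^Cd^2)$, and their tangents there are radial up to $O(q^Cd)$. The two parts of $B(y_e,d/2)$ that lie outside the neck are called \emph{caps}.

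Each edge now corresponds to the interval of $\theta$ between two endpoints of walls. We identify this interval affinely with $[0,1]$. Starting from each of the two endpoints, tangentially to the wall, we solve
\begin{equation}\label{edge}
k=\tfrac12Z\cdot\nu+F,
\end{equation}
where $\nu$ points away from the origin. We join the two solutions by a fixed cut-off on the middle third of the edge. Let $M$ be defined like $M_0$, using these two solutions. By continuous dependence on the data,
\begin{equation}\label{mismatch}
|M-M_0(b,a)|\le q^Cd .
\end{equation}

The walls and these arcs form a finite disjoint union $\Gamma$ of $C^{1,1}$ Jordan curves. The arcs are within $q^Cd^{2/3}$ of $\Gamma_0$ in the $C^1$ sense. Apart from the inner and outer faces, the components of the complement of $\Gamma$ correspond to the components of the graph. We call them \emph{basins} and still denote them by $U$. We record three consequences of the construction.
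\begin{enumerate}
\item[(G1)] Outside the discs $B(y_e,d/8)$, the curvature of $\Gamma$ is at most $Cq$, and $\Gamma$ has a tubular neighborhood of radius $q^{-C}d$.
\item[(G2)] Every point of a basin is the vertex of a circular sector contained in that basin, with radius and opening at least $q^{-C}$. In a neck, and in the two sectors that continue it, one takes a sector pointing away from $y_e$ and tilted towards the axis by a small multiple of $\gamma_e$.
\item[(G3)] Let $y_*$ be the midpoint $\xi=0$ of a wall. For $r\le d/3$, the circle $\partial B(y_*,r)$ meets the corresponding cap in a single arc, of angle at most $\pi+o(1)$. Indeed, each half of the wall moves away from the axis at an angle between $-o(1)$ and $\gamma_1/2+o(1)$. Moreover the curvature of the wall is at most $C/|f_e'|$.
\end{enumerate}

\section{Spectrum of the Laplacian on a domain with necks}

On a basin $U$ we consider the eigenvalue problem
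\begin{equation}\label{eig}
-\div(\nabla w+hZ\,Dw)+\tfrac12Z\cdot\nabla w=\lambda w,\qquad(\nabla w+hZ\,Dw)\cdot\nu=0\ \text{ on }\partial U .
\end{equation}
For $\lambda=1/4$ this is \eqref{eqw}. We regard $h\ge0$ as a parameter, small in terms of $q$, and we often drop the index $U$. We set
$$\|v\|^2=\int_Uv^2\mu,\qquad Q(v)=\int_U|\nabla v|^2\mu,\qquad\|v\|_1^2=Q(v)+\|v\|^2 .$$
Removing the necks from $U$ leaves one piece for each cell $\mathfrak c$. Let $\chi_{\mathfrak c}$ be the continuous function which equals $1$ on that piece, vanishes on the others, and is affine in $\xi$ in each neck. For a function $v$ on a neck, $\bar v(\xi)$ denotes the mean of $v\circ f_e$ on the vertical segment of abscissa $\xi$.

\begin{lem}\label{spectrum}
Problem \eqref{eig} has exactly one eigenvalue $\lambda_U$ within distance $c$ of $T_U^*/(4T_U)$. It is real and simple, and
$$\lambda_U=(1+o(1))\frac{T_U^*}{4T_U}.$$
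Let $w$ be a real eigenfunction with $\|w\|^2=A_U$. Then, up to sign,
\begin{equation}\label{approx}
\Big\|w-(A/\mathfrak m)^{1/2}\sum_{\mathfrak c}x^U_{\mathfrak c}\chi_{\mathfrak c}\Big\|_1=o(\sqrt A),
\end{equation}
and in each neck of $U$ we have $|\bar w(L_e)-\bar w(-L_e)|\asymp(A/\mathfrak m)^{1/2}$.
\end{lem}

\begin{proof}
Each cell of $\Gamma_0$ is the bi-Lipschitz image of a rhombus. We call \emph{core} the image of this rhombus shrunk by the factor $1-\sqrt d$. The cores of the cells of $U$ lie in $U$, and the rest of $U$ has measure at most $C\sqrt d$. For $v\in W^{1,2}(U)$, let $v_{\mathfrak c}$ be its mean on the core of $\mathfrak c$, and let $\Pi v=\sum v_{\mathfrak c}\chi_{\mathfrak c}$. By conformal invariance, a function affine in $\xi$ with total increment $1$ has Dirichlet integral $\gamma_e/(2L_e)$ in a neck. Therefore, with $\mathbf v=(v_{\mathfrak c})$,
\begin{equation}\label{discrete}
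\|\Pi v\|^2=(1+o(1))\,\mathfrak m\,|\mathbf v|^2,\qquad Q(\Pi v)=(1+o(1))\frac{\mu_U\gamma_U}{2T}\,\mathcal L_U\mathbf v\cdot\mathbf v .
\end{equation}
The ratio of the two coefficients is $\beta_U/(T\omega^2)\asymp1$.

The Poincar\'e inequality holds on each core with constant $C\omega$. By (G2), the Sobolev inequality $\|v\|_{L^4(U)}\le q^C\|v\|_1$ holds, so the $L^2$ norm of $v$ outside the cores is at most $q^Cd^{1/8}\|v\|_1$. Hence
\begin{equation}\label{pi1}
\|v-\Pi v\|=o(1)\|v\|_1 .
\end{equation}

Next we compare $v_{\mathfrak c}$ with the value of $\bar v$ at the end of a neck that opens into $\mathfrak c$. By \eqref{height} and the construction of $\Gamma$, this end is joined to the core by a chain of $O(\log(1/d))=O(q)$ dyadic pieces with bounded overlap. Each of them is uniformly bi-Lipschitz equivalent to a rectangle with ratio of sides $\gamma_e$. By the Poincar\'e inequality, consecutive means differ by at most $C\gamma_e^{-1/2}$ times the local $L^2$ norm of $\nabla v$. Summing, we get at the relevant end
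\begin{equation}\label{chain}
|\bar v(\pm L_e)-v_{\mathfrak c}|\le C(q/\gamma_e)^{1/2}Q(v)^{1/2}.
\end{equation}
For any $g$, the gradient of $\Pi g$ is supported in the necks. There $\mu$ is constant up to $O(d)$, and $\Pi g$ is affine in $\xi$ with slope $O(\|g\|/(L_e\sqrt{\mathfrak m}))$. Since $\mathfrak m\asymp\gamma_eq^{-2}$ and $L_e\asymp q^2$, integrating in $\xi$ and using \eqref{chain} gives
\begin{equation}\label{pi2}
|Q(v-\Pi v,\Pi g)|\le Cq^{-1/2}\|v\|_1\|g\| .
\end{equation}

Assume first that $a=h=0$. Then \eqref{eig} is the self-adjoint problem for the form $Q$ in $L^2(\mu)$. By \eqref{pi1} and \eqref{pi2},
$$\|v\|^2=\|\Pi v\|^2+o(\|v\|_1^2),\qquad Q(v)=Q(\Pi v)+Q(v-\Pi v)+o(\|v\|_1^2).$$
By the min-max principle and \eqref{discrete}, the first eigenvalues, as many as there are cells, are those of $\beta_U(T\omega^2)^{-1}\mathcal L_U$ up to $o(1)$. The next one tends to infinity. The eigenvalue corresponding to $\kappa_U$ is thus simple and uniformly isolated. Testing its equation with $w-\Pi w$ gives $\|w-\Pi w\|_1=o(\|w\|)$. Testing with the functions $\chi_{\mathfrak c}$ shows that $(w_{\mathfrak c})$ is an approximate eigenvector of $\mathcal L_U$. This proves \eqref{approx}.

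In general, we multiply \eqref{eig} by $v\mu$ and integrate. The resulting bilinear form is $Q(w,v)+O(|a|+h)\|w\|_1\|v\|_1$. By the perturbation theory of sectorial forms \cite[Chapter VI]{kato}, the simple isolated eigenvalue persists. It moves by $O(|a|+h)$, and so does the normalized eigenfunction in the norm $\|\cdot\|_1$. It stays real because the coefficients are real. The last assertion follows from \eqref{approx} and \eqref{chain}, because $x^U$ is not constant on any link.
\end{proof}

From now on $w$ denotes this eigenfunction on each basin, and $w=0$ on the inner and outer faces. For each vertex $e$ we put $c_e=\bar w'(0)$.

\begin{lem}\label{pointwise}
Let $h=0$ and let $U$ be a basin.
\begin{enumerate}
\item In $U$, outside the discs $B(y_e,d/4)$, we have $|\nabla w|^2\le d^{-C}A_U$.
\item If a cap at $e$ lies in $U$, then on its wall the trace from the cap satisfies $|\nabla w|^2|f_e'|\le d^{-C}A_U$.
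\item If the neck at $e$ lies in $U$, then $q^{-C}A_U\le c_e^2\le q^CA_U$, and on the walls the trace from the neck satisfies
$$\Big|\,|\nabla w|^2|f_e'|-\frac{c_e^2}{|f_e'|}\Big|\le d^2 .$$
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Delta w=\frac12Z\cdot\nabla w-\lambda w$ with the Neumann condition, and $\|w\|_1^2\le CA$. Assertion (1) follows from (G1) and local estimates.

For (2) we use Bonnet's argument \cite{b}. The cap is uniformly Lipschitz at scale $d$, so $w^2\le d^{-C}A$ in its intersection with $B(y_*,d/3)$. Let $\mathcal D(r)$ be the Dirichlet integral of $w$ on the part of the cap inside $B(y_*,r)$. We multiply the equation by $w$ minus its mean on the arc in (G3), and apply Wirtinger's inequality on that arc. This gives
$$\mathcal D(r)\le\big(\tfrac12+o(1)\big)r\mathcal D'(r)+\tfrac1{10}\mathcal D(r)+d^{-C}Ar^2 .$$
Hence $\mathcal D\le\frac23r\mathcal D'+d^{-C}Ar^2$, and by integration $\mathcal D(r)\le d^{-C}Ar^{3/2}$. At a point of the wall in $B(y_e,d/4)$, the local gradient estimate at scale $c|f_e'|$ now gives $|\nabla w|^2\le d^{-C}A|f_e'|^{-1/2}$. Together with (1), this proves (2).

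For (3), let $W=w\circ f_e$. It satisfies the Neumann condition on the long sides of the rectangle. Integrating its equation over the neck, whose area is at most $Cd^2$, we find
$$|\bar w'(\xi)-c_e|\le C\gamma_e^{-1}d\sqrt A\qquad\text{for }|\xi|\le L_e .$$
The bounds on $c_e$ then follow from the last assertion of Lemma \ref{spectrum}. Next,
$$|\Delta W|\le C|f_e'|\,|\nabla W|+C|f_e'|^2|W|,$$
and both $\nabla W$ and $|f_e'|W$ have $L^2$ norm at most $C\sqrt A$. Local estimates on squares of side $\gamma_e$ give
$$|\nabla W|+|f_e'|\,|W|\le q^C\sqrt A\qquad\text{for }|\xi|\le L_e-1 .$$
The quantity to be estimated is $\big||\nabla W|^2-c_e^2\big|/|f_e'|$. For $|\xi|\ge L_e-1$ it is at most $d^{-C}A$, by (1). For $4q\le|\xi|\le L_e-1$ we have $|f_e'|\ge cAd^{-3}$, so it is at most $q^Cd^3$. Finally, for $|\xi|\le8q$ we have $|\Delta W|\le d^{-10}A^{3/2}$. We expand $W$ in a cosine series in $\eta$. The nonconstant harmonic modes decay away from $|\xi|=8q$ at a rate at least $\pi/\gamma_e>1$, so
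\begin{equation}\label{throat}
|\nabla W-(c_e,0)|\le q^Cd^4\sqrt A\qquad\text{for }|\xi|\le4q .
\end{equation}
Since $|f_e'|\ge cAd$, the quantity is at most $q^Cd^3$ in this range too.
\end{proof}

\section{A fixed point argument}

\begin{prop}\label{exist}
If $q$ is large enough, there is a uniform sequence of profiles, each of them given by a point of $\mathcal P$ and satisfying $T_U=(1+o(1))T_U^*$ for all $U$.
\end{prop}

\begin{proof}
Given a point of $\mathcal P$, we construct $\Gamma$, $\lambda_U$, $w$ and $c_e$ as above, and we compute $k^*$ on $\Gamma$. On the walls we let $\nu$ point into the neck. We define new parameters by
\begin{align*}
(\hat b,\hat a)&=(b,a)-DM_0(0)^{-1}M,&\hat T_U&=4\lambda_UT_U,\\
\hat\ell_e&=T_U+\log\frac{c_e^2}{\sin(\gamma_e/2)},&\hat F&=k^*-\tfrac12Z\cdot\nu,\\
\hat\phi_{e,\pm}(\xi/L_e)&=k^*|f_e'|-\frac{c_e^2}{|f_e'|}\quad\text{at }\xi\pm i\gamma_e/2 .
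\end{align*}
These do not depend on the signs of the eigenfunctions.

Consider first $h=0$. Lemma \ref{nondeg} and \eqref{mismatch} give $|(\hat b,\hat a)|\le q^Cd$. Lemma \ref{spectrum} gives $\hat T_U=(1+o(1))T_U^*$. By Lemma \ref{pointwise}, formula \eqref{kstar} and the bound $|f_e'|\le Cd$,
$$|\hat\ell_e|\le C\log q,\qquad|\hat F|\le d^2,\qquad|\hat\phi_{e,\pm}|\le Cd .$$
We fix $q$ so large that the new parameters satisfy all the constraints defining $\mathcal P$ with a margin.

For this $q$, the sets $\Gamma$ are bounded in $C^{1,1}$ and have tubular neighborhoods of a fixed radius. By elliptic estimates the functions $w$ are bounded in $C^{1,1/2}$ on each basin. They differ from their values at $h=0$ by $O(h)$ in this norm, and so do the numbers $\lambda_U$, uniformly on $\mathcal P$. So for all small $h>0$ our map still sends $\mathcal P$ into itself. Its image is precompact, because $\hat F$ and $\hat\phi_{e,\pm}$ are bounded in $C^{0,1/2}$.

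The map is also continuous. Indeed, if the parameters converge, the maps $f_e$ converge in $C^1$ by the bounds and the uniqueness in Lemma \ref{neck}. Hence the sets $\Gamma$ converge in $C^1$. The eigenpairs then converge in $C^1$ up to sign, by compactness and the uniqueness in Lemma \ref{spectrum}. Schauder's theorem gives a fixed point.

At a fixed point $\lambda_U=1/4$, so \eqref{eqw} holds. We also have $M=0$, so on each edge the two solutions of \eqref{edge} coincide, and $F=\hat F$ gives $k=k^*$ there. Finally $\ell_e=\hat\ell_e$ means that $c_e^2=\varepsilon_e\sin(\gamma_e/2)$. The left-hand side of \eqref{wall} is $k|f_e'|$, so $\phi=\hat\phi$ gives $k=k^*$ on the walls. Thus \eqref{eqk} holds.

If $\Gamma$ is of class $C^{j,1/2}$ with $j\ge1$, then so is $w$, and the equation $k=k^*$ shows that $\Gamma$ is of class $C^{j+1,1/2}$. Therefore $\Gamma$ and $w$ are smooth, with bounds independent of $h$. Taking $h=1/(2n+1)$ for all large $n$ gives a uniform sequence of profiles.
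\end{proof}

\section{Proof of main result}

\begin{proof}[Proof of Theorem \ref{mainth}]
We take $q$ large and then $N$ large in terms of $q$. Let $(\Gamma,w,a)$ be the profile of Proposition \ref{exist}, and let $(u,K)$ be its spiral pair. By Proposition \ref{minimal}, it is a reduced global minimizer and $u+\one_\Omega$ is a minimizer in $B_1$. Property (1) and the smoothness of $K\setminus\{0\}$ are clear from \eqref{lift}.

We prove that $a\ne0$. Suppose that $a=0$. The weight in Lemma \ref{balance} is $\mu+O(h)$ on the support of $w$. By \eqref{dominant}, the basins other than $U_0$ contribute at most $C\sum_{U\neq U_0}A_U\le e^{-cq^2}A$ to the integral, where $A=A_{U_0}$. So the lemma gives
\begin{equation}\label{contra}
\int_{U_0}w\,\partial_\theta w\,\mu=o(\omega A).
\end{equation}
On $U_0$ the angle $\theta$ is a single-valued function of size $O(\omega)$. Testing \eqref{eig} with $\theta w\mu$, we find
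\begin{equation}\label{test}
\int_{U_0}\frac{w\,\partial_\theta w}{|y|^2}\,\mu=\int_{U_0}\theta\,\big(\tfrac14w^2-|\nabla w|^2\big)\mu+O(hA).
\end{equation}
We evaluate the right-hand side with \eqref{approx}. The three cells are symmetric about $\theta=-\omega$, $\theta=0$ and $\theta=0$ respectively. Hence
$$\int_{U_0}\theta\,w^2\mu=-\omega A\,(x_1^2+o(1)).$$
The energy $Q(w)=A/4+o(A)$ is carried, up to $o(A)$, by the two necks. The vertical one lies at $\theta=o(\omega)$. The horizontal one lies at $\theta=-\omega/2+o(\omega)$, and by \eqref{path} its share of the energy is, up to $o(1)$,
$$(x_1-x_2)^2/\kappa_{U_0}=x_1(x_1-x_2).$$
The right-hand side of \eqref{test} is therefore
$$\frac{\omega A}8\big(-2x_1^2+x_1(x_1-x_2)+o(1)\big)=\frac{\omega A}8\,(x_1x_3+o(1)).$$
On the left we have $|y|^{-2}=r_{U_0}^{-2}+O(\omega)$. Moreover $\int_{U_0}|w||\nabla w|=o(A)$, because the $L^2$ norm of $w$ in the necks and that of $\nabla w$ outside them are both $o(\sqrt A)$. By \eqref{contra}, the left-hand side of \eqref{test} is thus $o(\omega A)$. This is a contradiction for large $q$, since $x_1x_3$ is a fixed nonzero number. So $a\neq0$.

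The set $\Gamma$ is not a union of circles centered at $0$, so only finitely many rotations preserve it. Hence $K_r=\Rot_{a\log r}K$ is a nonconstant periodic function of $\log r$. If $K$ were a cone, with any vertex, then $K_r$ would converge as $r\to\infty$. This proves (2).

Finally, the rescalings of $u+\one_\Omega$ differ from $u\circ\Rot_{-a\log r}$ by a constant on each component of $\R^N\setminus K_r$. Such constants are subtracted in the definition of a blow-up limit \cite{b,d}. Every angle is a limit of $a\log r$ modulo $2\pi$ as $r\to0$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
For the minimizer above, $\Phi(u_r,K_r)$ is monotone and periodic in $\log r$, hence constant. This proves (1).

For (2), let $e$ be the horizontal link of $U_0$, let $\varepsilon=\varepsilon_e$, and let $y_*$ be the midpoint of one of its walls. Since $\gamma_e\ge c$, the neck contains a sector with vertex $y_*$, opening $c$ and radius $c\varepsilon$. In this sector $|\nabla w|^2\ge c/\varepsilon$, by \eqref{throat} and the identity $c_e^2=\varepsilon\sin(\gamma_e/2)$. Take $X_0=(y_*/\Lambda,z_0)\in K$ with $|z_0|=1$. In polar coordinates,
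$$\varphi_{X_0}(r)=\frac{|\mathbb S^{N-1}|}{r}\int_0^r\sigma\;\mathbb E\,|\nabla u|^2(X_0+\sigma\mathbf v)\,d\sigma,$$
where $\mathbf v=(\mathbf v',\mathbf v'')\in\C\times\R^n$ is uniformly distributed on the unit sphere. As $N\to\infty$, the vector $\Lambda\mathbf v'$ converges in law to a Gaussian vector $\mathbf g$ of density $\mu/(4\pi)$, while $\mathbf v''\cdot z_0\to0$. In the limit, the point $X_0+\sigma\mathbf v$ has $t=\sqrt{1+\sigma^2}$, and $y=y_*+\sigma\mathbf g+O(\sigma^2)$ when $|\mathbf g|\le1$. For $\varepsilon/2\le\sigma\le\varepsilon$, this point $y$ lies in the sector with probability at least $c$. By \eqref{form1}, for large $N$,
$$\varphi_{X_0}(\varepsilon)\ge c\Lambda|\mathbb S^{N-1}| .$$

On the other hand, the spiral invariance gives $\varphi_{X_0}(r)=\varphi_{X_r}(1)$ for a point $X_r$ with $|X_r|=|X_0|/r$. Since $|\nabla u|^2=O(1/R)$, we can let $r\to\infty$, and we obtain
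$$\lim_{r\to\infty}\varphi_{X_0}(r)=\varphi_0(1)=|\mathbb S^{N-1}|\;\mathbb E\,|\nabla u|^2(\mathbf v)\le C\Lambda|\mathbb S^{N-1}|\int_\C P(w)\,dy .$$
The last integral is at most $Cq^2e^{-cq^2}$. For large $q$ the limit is thus smaller than $\varphi_{X_0}(\varepsilon)$. Since $\nabla u$ is bounded near $X_0$, we also have $\varphi_{X_0}(r)\to0$ as $r\to0$. So $\varphi_{X_0}$ is not monotone.
\end{proof}

\begin{thebibliography}{99}

\bibitem{al} U.~Abresch and J.~Langer. The normalized curve shortening flow and homothetic solutions. \emph{J. Differential Geom.}, 23:175--196, 1986.

\bibitem{ak} M.~Allen and D.~Kriventsov. A spiral interface with positive Alt--Caffarelli--Friedman limit at the origin. \emph{Anal. PDE}, 13:201--214, 2020.

\bibitem{afp} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

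\bibitem{b} A.~Bonnet. On the regularity of edges in image segmentation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 13:485--528, 1996.

\bibitem{bd} A.~Bonnet and G.~David. Cracktip is a global Mumford-Shah minimizer. \emph{Ast\'erisque}, 274, 2001.

\bibitem{bl} D.~Bucur and S.~Luckhaus. Monotonicity formula and regularity for general free discontinuity problems. \emph{Arch. Ration. Mech. Anal.}, 211:489--511, 2014.

\bibitem{cdv} Y.~Colin de Verdi\`ere. Construction de laplaciens dont une partie finie du spectre est donn\'ee. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 20:599--615, 1987.

\bibitem{crapper} G.~D. Crapper. An exact solution for progressive capillary waves of arbitrary amplitude. \emph{J. Fluid Mech.}, 2:532--540, 1957.

\bibitem{davey} B.~Davey. Parabolic theory as a high-dimensional limit of elliptic theory. \emph{Arch. Ration. Mech. Anal.}, 228:159--196, 2018.

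\bibitem{d} G.~David. \emph{Singular sets of minimizers for the Mumford-Shah functional}. Progress in Mathematics 233, Birkh\"auser, 2005.

\bibitem{dl} G.~David and J.-C. L\'eger. Monotonicity and separation for the Mumford-Shah problem. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 19:631--682, 2002.

\bibitem{dea} F.~Deangelis. Solution of the Mumford-Shah conjecture. arXiv:2609.26732, 2026.

\bibitem{dlf} C.~De Lellis and M.~Focardi. The regularity theory for the Mumford-Shah functional on the plane. arXiv:2308.14660.

\bibitem{fhls} J.~Fischer, S.~Hensel, T.~Laux, and T.~M. Simon. Local minimizers of the interface length functional based on a concept of local paired calibrations. Preprint, 2022.

\bibitem{hirsch} J.~Hirsch. Nonunique tangent maps at isolated singularities of minimizing $p$-harmonic maps. arXiv:2509.02740, 2025.

\bibitem{ilm} T.~Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.}, 108(520), 1994.

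\bibitem{kato} T.~Kato. \emph{Perturbation theory for linear operators}. Springer, second edition, 1976.

\bibitem{kin} W.~Kinnersley. Exact large amplitude capillary waves on sheets of fluid. \emph{J. Fluid Mech.}, 77:229--241, 1976.

\bibitem{lawlor} G.~R. Lawlor. A sufficient criterion for a cone to be area-minimizing. \emph{Mem. Amer. Math. Soc.}, 91(446), 1991.

\bibitem{lmg} A.~Lemenant. On the homogeneity of global minimizers for the Mumford-Shah functional when $K$ is a smooth cone. \emph{Rend. Semin. Mat. Univ. Padova}, 122:129--159, 2009.

\bibitem{lrig} A.~Lemenant. A rigidity result for global Mumford-Shah minimizers in dimension three. arXiv:1403.3642, 2014.

\bibitem{morini} M.~Morini. Global calibrations for the non-homogeneous Mumford-Shah functional. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 1:603--648, 2002.

\bibitem{oai} OpenAI. Interior regularity of planar Mumford--Shah minimizers. Preprint, github.com/openai/math, 2026.

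\bibitem{per} G.~Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159, 2002.

\bibitem{weiss} G.~S. Weiss. Partial regularity for a minimum problem with free boundary. \emph{J. Geom. Anal.}, 9:317--326, 1999.

\bibitem{white} B.~White. Nonunique tangent maps at isolated singularities of harmonic maps. \emph{Bull. Amer. Math. Soc.}, 26:125--129, 1992.

\end{thebibliography}

\end{document}
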